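\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[french,english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{theoreme}{Th\'eor\`eme}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\Qpb}{\overline{\Q}_p}
\newcommand{\Fpb}{\overline{\F}_p}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}

\title{Extensions of $\Q$ wildly ramified at $p$ only,\\ with prescribed completion at $p$}
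\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p\ge 5$ be a prime. We show that every finite extension of $\Q_p$ is a completion of a number field which is unramified outside $2$ and $p$, and tamely ramified at $2$. Thus one wildly ramified prime suffices in the theorem of Chenevier and Clozel on decomposition groups. The proof uses no automorphic forms.
\end{abstract}

{\selectlanguage{french}
\begin{abstract}
Soit $p\ge 5$ un nombre premier. Nous montrons que toute extension finie de $\Q_p$ est un compl\'et\'e d'un corps de nombres non ramifi\'e hors de $2$ et $p$, et mod\'er\'ement ramifi\'e en $2$.
\end{abstract}

\section*{Version fran\c{c}aise abr\'eg\'ee}
Soit $S$ un ensemble fini de nombres premiers contenant $p$. Chenevier et Clozel~\cite{CC} ont montr\'e que l'extension maximale de $\Q$ non ramifi\'ee hors de $S$ est dense dans $\Qpb$ d\`es que $S$ contient un second nombre premier $\ell$. Ils utilisent des repr\'esentations $\ell$-adiques, qui sont sauvagement ramifi\'ees en $\ell$. Nous nous passons de cette ramification sauvage.

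\begin{theoreme}
Soient $p\ge5$ et $\Omega$ l'extension maximale de $\Q$ non ramifi\'ee hors de $2$ et $p$ et mod\'er\'ement ramifi\'ee en $2$. Alors $\Omega\,\Q_p=\Qpb$.
\end{theoreme}

Les extensions mod\'er\'ees de $\Q_p$ proviennent de la $p$-torsion des jacobiennes de certains rev\^etements de $X_1(2p^k)$. Les extensions sauvages s'obtiennent ensuite \`a l'aide de racines d'unit\'es globales.
}

\section{Introduction}
This paper concerns the decomposition group at $p$ in Galois groups with restricted ramification. Fix an embedding $\overline{\Q}\subset\Qpb$. Ramification at infinity is always allowed. For a finite set of primes $S$, let $\Q_S$ be the maximal extension of $\Q$ unramified outside $S$. The following question was raised by Greenberg, among others (see~\cite{Ch,CC}).

\begin{question}\label{q}
Let $p\in S$. Is the map $\Gal(\Qpb/\Q_p)\to\Gal(\Q_S/\Q)$ injective?
\end{question}

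A positive answer implies that every integer divides $[\Q_S:\Q]$, a point left open by Milne~\cite[I, \S4]{Mi}. Chenevier~\cite{Ch} proved injectivity when $S$ contains a prime $\ell\ne p$ such that $\ell\equiv3\bmod 4$ and $-\ell$ is a square modulo $p$. Chenevier and Clozel~\cite[Th\'eor\`eme A]{CC} proved it as soon as $S$ contains any prime $\ell\neq p$. Both proofs use the $\ell$-adic representations of automorphic forms with a prescribed inertial type at $p$. These representations have distinct Hodge--Tate weights, so they are infinitely wildly ramified at $\ell$. One cannot take $\ell=p$, because the field cut out by a $p$-adic representation need not contain the field cut out by its inertial type. Where $p$ is the only wild prime, the earlier results that we know of concern pro-$p$ quotients; see for instance~\cite{Wi,Sc}.

We show that the second prime can be kept tame. Let $\Omega$ be the maximal extension of $\Q$ which is unramified outside $\{2,p\}$ and tamely ramified at $2$.

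\begin{thm}\label{main}
For every prime $p\ge5$, the map $\Gal(\Qpb/\Q_p)\to\Gal(\Omega/\Q)$ is injective. Equivalently, $\Omega\,\Q_p=\Qpb$.
\end{thm}

This falls short of the case $S=\{p\}$ of Question~\ref{q}, which is left open in~\cite{CC}: we do not remove the prime $2$. Nor do we treat $p=2,3$.

Our approach is geometric. In Section~\ref{s:seed} we construct one covering of $\PP^1-\{0,\infty,\pm1\}$ which has no wild ramification at $2$, and whose group is not a $p$-group. For this we use Vidal's form~\cite{Vi} of a method of Deligne~\cite{Il}. In Section~\ref{s:circle} we find a $p$-adic circle over which such a covering has large monodromy. In Section~\ref{s:tame} we pull the covering back to $X_1(2p^k)$ by a square root of a Weierstrass unit~\cite{KL}. Near one cusp this unit has the form $1+2z^m$, where $m$ is any even integer prime to $p$, and yet no bad reduction appears at the odd primes dividing $m$. This forces tame inertia at $p$ to act on the mod $p$ cohomology of the pullback. The idea of creating components of positive $p$-rank in the reduction of a covering comes from the work of Tamagawa~\cite{Ta}, Lepage~\cite{Le} and Mochizuki--Tsujimura~\cite{MT} on resolution of nonsingularities. In Section~\ref{s:wild} we treat wild inertia with a transcendence theorem of Waldschmidt and Masser.

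From now on, $p\ge5$, $L=\Omega\,\Q_p$ and $N=\Gal(\Qpb/L)$. The group $N$ is normal in $\Gal(\Qpb/\Q_p)$, and we must show that it is trivial.

\section{A local system tamely ramified at 2}\label{s:seed}
We use two general facts about \'etale sheaves. The first is the following (\cite[XIII]{SGA1}, \cite[4.7.1]{Ka}).

\medskip\noindent(L) {\it Let $B$ be regular, flat and of finite type over $\Z[1/p]$. Let $\pi:Z\to B$ be the complement of a finite \'etale divisor in a smooth proper curve. Then $R^i\pi_!$ takes lisse $\Z_p$-sheaves to lisse $\Z_p$-sheaves.}

\medskip
For the second, let $Z$ be a normal connected variety over $\Q_2^{\rm nr}$, and $\bar Z$ a normal compactification of $Z$ over $\Z_2^{\rm nr}$. Take the images in $\pi_1(Z)$ of the $2$-Sylow subgroups of the groups $\pi_1(\bar Z_{(x)}\times_{\bar Z}Z)$, where $x$ runs over the geometric points of $\bar Z$, and form the closure of the union of their conjugates. Let $E_Z$ be the intersection of these sets over all $\bar Z$. For $Z=\mathrm{Spec}\,\Q_2^{\rm nr}$ it is the wild inertia group. For any variety $Z$ over $\Q_2^{\rm nr}$, let $I(Z)$ be the group of virtual constructible $\F_p$-sheaves with the following property: there is a stratification of $Z$ by normal connected $Z_i$ such that, on each $Z_i$, the virtual sheaf is lisse and its Brauer character vanishes on $E_{Z_i}$. Vidal's theorem (\cite{Vi}; see also \cite[Theorem 1.1]{Gu}) states:

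\medskip\noindent(V) {\it For every morphism $f$ of varieties over $\Q_2^{\rm nr}$, the maps $f^*$ and $Rf_!$ preserve the groups $I$.}

\medskip
Consider a lisse $\F_p$-sheaf of rank $n$ on a variety over a number field $K$ unramified at $2$. We call it {\it tame at $2$} if its class is congruent to $n$ modulo $I$ for every embedding $K\to\Q_2^{\rm nr}$. This means that the sets $E_{Z_i}$ act trivially on it. So the property depends only on the Galois covering cut out by the sheaf, and we use the same words for that covering.

Let $V=\PP^1-\{0,\infty,1,-1\}$ over $\Z[1/2p]$, with coordinate $u$.

\begin{prop}\label{seed}
There is a lisse $\F_p$-sheaf $\cG$ of rank $15$ on $V$ which is tame at $2$, and whose geometric monodromy group is not a $p$-group.
\end{prop}

\begin{proof}
Put $t=u^2$. Let $\pi:X\to V$ be the space of polynomials $g=x^2+bx+c$ such that $c\,(b^2-4c)\,g(1)\,g(t)$ is invertible. Let $\cE$ be the first $\Z_p$-cohomology sheaf of the elliptic curve $y^2=xg(x)$ over $X$. Let $\cL$ be the rank one sheaf attached to $\sqrt{g(1)g(t)}$, and put $\cW=\cL\otimes\Sym^4\cE$. On the \'etale double covering of $X$ which orders the roots of $g$, the map $\pi$ is a composite of two maps as in (L). Since $p$ is odd, it follows that $R^i\pi_!$ preserves lisse sheaves.

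\medskip
{\it Step 1: $R^i\pi_!\cW\otimes\Q_p=0$ for $i\neq2$.} Let $X_u$ be a geometric fibre in characteristic $0$. It is a smooth affine surface, and $\cW\otimes\Q_p$ is self-dual on it. So it suffices to show that $H^0$ and $H^1$ vanish, and for this we may pass to a dense open subset. Where $b\neq0$, use the coordinates $z=c/b^2$ and $s=1/b$, so that
\begin{equation}\label{scale}
g(x)=b^2G_z(sx),\qquad G_z(x)=x^2+x+z.
\end{equation}
Then $\Sym^4\cE\otimes\Q_p$ is pulled back from the $z$-line. It is irreducible of rank $5$ there, because $y^2=xG_z(x)$ is not isotrivial. Over a dense open subset of the $z$-line, the fibres are lines with $6$ punctures on which $\cL$ is non-trivial. Hence $\cL$ has $h^0=0$ and $h^1=4$ on these fibres. An irreducible local system of rank $5$ has no non-zero map to one of rank $4$, so the Leray spectral sequence gives the claim.

We let $\cG$ be the reduction of a lattice in $R^2\pi_!\cW\otimes\Q_p$. By Step 1, its class is that of $R\pi_!(\cW/p)$.

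\medskip
{\it Step 2: two character sums.} Let $u\in V(\F_q)$, and let $\epsilon$ be the quadratic character of $\F_q$, so that $\epsilon(t)=1$. Put
$$w(g)=\epsilon(g(1)g(t)),\qquad a(g)=-\sum_{x\in\F_q}\epsilon(xg(x)),\qquad S_k(t)=\sum_{g\in X_u(\F_q)}w(g)\,a(g)^k .$$
We claim that
\begin{equation}\label{sums}
S_0(t)=4-q,\qquad S_2(t)=6q+6 .
\end{equation}
We first sum over all non-zero $g$ of degree $\le2$ modulo scalars. The values of $g$ at three distinct points are independent, so $\sum w(g)=0$. Next,
$$\sum w(g)a(g)^2=\sum_{x,y}\epsilon(xy)J(x,y),\qquad J(x,y)=\sum_g\epsilon\big(g(1)g(t)g(x)g(y)\big).$$
If $\{x,y\}=\{1,t\}$ then $J=q(q-1)$. In all other cases where $1,t,x,y$ are not distinct, $J=0$. At four distinct points $x_i$, the values of $g$ satisfy the single relation $\sum c_ig(x_i)=0$, with $c_i=\prod_{j\ne i}(x_i-x_j)^{-1}$. The product of the $c_i$ is a square, and the fourth power of the quadratic Gauss sum is $q^2$. Hence $J=q$ in this case, and
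$$\sum w(g)a(g)^2=q\big((-2)^2-(q-3)\big)+2q(q-1)=q^2+5q .$$
The classes $g$ outside $X_u$ are $1,\ x,\ x^2$ and, for $r\neq0$, the classes $x-r$, $x(x-r)$ and $(x-r)^2$. These six types contribute $1,1,1,-2,-2,q-3$ to $\sum w$. They contribute $0,(q-1)^2,0,-2,-2,q-3$ to $\sum wa^2$. This gives~\eqref{sums}.

By the trace formula and Chebotarev's theorem, $R\pi_!(\cL\oplus\cL\otimes\cE^{\otimes2})\otimes\Q_p$ therefore has class $10\,\Q_p+5\,\Q_p(-1)$.

\medskip
{\it Step 3: $\cG$ is tame at $2$.} We work over $\Q_2^{\rm nr}$. We show that every element of $E_X$ has order dividing $4$ on $\cE/p$. Choose a normal compactification $\bar X$ on which the $j$-invariant extends to a map to $\PP^1$. Let $\Gamma=\pi_1(\bar X_{(x)}\times_{\bar X}X)$, and let $\Gamma'$ be the kernel of its action $\Gamma\to\mathbf{SL}_2(\F_3)$ on the $3$-torsion. The normalization of $\bar X_{(x)}$ in the corresponding covering is strictly local. It maps to the modular curve $X(3)$, since $X(3)$ is finite over the $j$-line. So $\Gamma'$ acts on the $p$-torsion trivially or, at a cusp, unipotently. If $\gamma$ lies in a $2$-Sylow subgroup of $\Gamma$, then $\gamma^4\in\Gamma'$, and hence $\gamma^4$ acts trivially.

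The eigenvalues of an element of $E_X$ on $\cE/p$ are thus $(1,1)$, $(-1,-1)$ or $(i,-i)$. The Brauer character of $\Sym^4\cE/p$ takes the values $5,5,1$ on them, and so does that of $(\Z_p\oplus\cE^{\otimes2})/p$. Therefore $\cW/p$ and $(\cL\oplus\cL\otimes\cE^{\otimes2})/p$ are congruent modulo $I(X)$. By (V) and Step 2, $\cG$ is congruent to $15$ modulo $I(V)$.

\medskip
{\it Step 4: the monodromy.} Suppose that the geometric monodromy group of $\cG$ is a $p$-group. Then the semisimplification of $\cG$ is pulled back from $\mathrm{Spec}\,\Z[1/2p]$. So the trace of Frobenius, which is $S_4-3qS_2+q^2S_0$ modulo $p$, is constant on $V(\F_q)$. Take $\F_9=\F_3(i)$, where $t=-1$ and $t=i$ are squares. By~\eqref{scale}, for $b\ne0$ the number $a(g)^2$ depends only on $z$, and $w(g)=\epsilon(G_z(s)G_z(ts))$. The resulting sums are listed in Table~\ref{table}; they agree with~\eqref{sums}. They give $S_4(-1)=3696$ and $S_4(i)=2544$. The difference is $1152=2^7\cdot3^2$, which is prime to $p$. This is a contradiction.
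\end{proof}

\begin{table}
\small
$$\begin{array}{|c|cccc|cc|}\hline
&\multicolumn{4}{c|}{b\neq0,\ z=}&\multicolumn{2}{c|}{b=0,\ c=}\\
&-1&1\pm i&\pm i&-1\pm i&\pm1,\pm i&\pm1\pm i\\\hline\hline
a(g)^2&4&4&4&16&36&0\\\hline
\sum w(g),\ t=-1&4&-8&-8&0&3&4\\
\sum w(g),\ t=i&-3&0&0&0&2&-4\\\hline
\end{array}$$
\caption{\small The curves $y^2=x(x^2+bx+c)$ over $\F_9$. Each sum is over all $g$ in the column.}
\label{table}
\end{table}

\section{Monodromy over a $p$-adic circle}\label{s:circle}
We use Berkovich spaces over $\C_p$. Consider a branched Galois covering of $\PP^1$ with group $G$. For a connected analytic domain $D\subset\PP^1$, we write $G(D)$ for the stabilizer of a connected component of the inverse image of $D$. It is defined up to conjugacy. Suppose that $D$ is an increasing union of discs $D_n$, or a decreasing intersection of compact connected domains $D_n$. Then $G(D_n)=G(D)$ for large $n$.

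\begin{lem}\label{annulus}
Let $B\subset D\subset D'$, where $B$ is a closed disc, $D$ is an open disc and $D'$ is connected. Suppose that $D$ contains a single branch point at most, that this point lies in $B$, and that $G(D)$ is a $p$-group. Then $G(D'-B)=G(D')$.
\end{lem}

\begin{proof}
If $G(D-B)$ were a proper subgroup of $G(D)$, it would lie in a normal subgroup of index $p$. This gives a connected $\Z/p$-covering of $D$ which splits over $D-B$. Gluing it to the split covering of $\PP^1-B$, we get a connected $\Z/p$-covering of $\PP^1$ with at most one branch point, which is impossible. So each component above $D$ contains exactly one component above $D-B$. The lemma follows from the open cover $D'=(D'-B)\cup D$.
\end{proof}

Let $\zeta$ be a primitive $p$-th root of unity, $K=\Q(\zeta)$ and $R=\Z[\zeta,1/2p]$.

\begin{prop}\label{circle}
There are a finite \'etale Galois covering $Y\to V_R$ which is tame at $2$, and a circle $A=\{|u-1|=r\}$ with $r\in p^{\Q}$ and $r<1$, such that the group $H=G(A)$ has an irreducible $\Fpb$-representation of dimension at least $2$.
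\end{prop}

\begin{proof}
We first find a sheaf $\cG'$ on $V_R$, tame at $2$, whose monodromy over the disc $|u-1|<1$ is not a $p$-group. If the monodromy of $\cG$ over $|u|>1$ is not a $p$-group, we pull $\cG$ back by the automorphism $u\mapsto(u+1)/(u-1)$ of $V$. Otherwise we apply Lemma~\ref{annulus} with $D'=\PP^1$. It shows that the monodromy of $\cG$ over $|u|<|\zeta-1|^{-1}$ is not a $p$-group. Let $V'=\Gm-\mu_{2p}$ over $R$, and consider the maps
$$\lambda,\psi:V'\to V_R,\qquad \lambda(x)=\frac{\zeta+1}{\zeta-1}\cdot\frac{x-1}{x+1},\qquad\psi(x)=x^p .$$
The map $\lambda$ is well defined because it sends $1,-1,\zeta,\zeta^{-1}$ to $0,\infty,1,-1$. It identifies the disc $|x-1|<1$ with the disc $|u|<|\zeta-1|^{-1}$. The map $\psi$ is an \'etale $\Z/p$-covering, and the inverse image of $|u-1|<1$ is $|x-1|<1$. So $\cG'=\psi_*\lambda^*\cG$ has the required monodromy. It is tame at $2$ by (V), since $\psi_*\F_p$ is unipotent.

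Let $Y$ be the covering cut out by $\cG'$. Its ramification index at $u=1$ is a power of $p$. Indeed, by Abhyankar's lemma~\cite[XIII, 5.2]{SGA1} it is prime to every residue characteristic of $R$. It is odd because the $2$-Sylow subgroup of the inertia group at $u=1$ lies in $E_Z$ for every dense open $Z\subset V_{\Q_2^{\rm nr}}$.

Let $B_s$ be the disc $|u-1|\le s$. The group $G(B_s)$ is a $p$-group for small $s$, but not for $s$ close to $1$. By the remarks above, there is a smallest $r\in(0,1)$ such that $G(B_r)$ is not a $p$-group, and the group of the open disc $|u-1|<r$ is a $p$-group. Lemma~\ref{annulus} gives $G(B_r-B_s)=G(B_r)$ for all $s<r$. Letting $s$ tend to $r$, we get $H=G(B_r)$.

A cyclic quotient of $H$ of order $n$ prime to $p$ defines a connected \'etale covering of $B_r$. It is trivial, because every unit on a closed disc is an $n$-th power. So $H$ has no non-trivial character with values in $\Fpb^\times$. As $H$ is not a $p$-group, it has an irreducible $\Fpb$-representation of dimension at least $2$. Finally, if $r$ were not in $p^\Q$, then $A$ would be a single point with residue field $\Fpb$. The group $H$ would then be an extension of an abelian group by a $p$-group, and would have no such representation.
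\end{proof}

\section{Tame inertia at $p$}\label{s:tame}
Choose $\varpi\in\Qpb$ with $|\varpi|=r$, and put $v=(u-1)/2\varpi$, so that $A=\{|v|=1\}$. Let $Y_A$ be a connected component of the inverse image of $A$, with stabilizer $H$. Its canonical reduction is a connected reduced affine curve $W$ over $\Fpb$, with an action of $H$ and a finite map $\phi:W\to\Gm$. The group $H$ acts transitively on the geometric generic fibre of $\phi$. The stabilizers are the inertia groups above the Gauss valuation. They are $p$-groups, since the value group is divisible.

For $m$ prime to $p$, let $W_m$ be the pullback of $W$ by the $m$-th power map of $\Gm$. For a continuous character $\chi:\prod_{\ell\ne p}\Z_\ell(1)\to\Fpb^\times$, let $\cL_\chi$ be the Kummer sheaf on $\Gm$. Then
\begin{equation}\label{decomp}
H^1_c(W_m,\Fpb)=\bigoplus_{\chi^m=1}H^1_c(W,\phi^*\cL_\chi)
\end{equation}
is the decomposition into eigenspaces for $\mu_m$.

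\begin{lem}\label{mellin}
Let $\ell\neq p$ be a prime and $e\ge1$. There are infinitely many $\chi$ of order divisible by $\ell^e$ such that $H^1_c(W,\phi^*\cL_\chi)\neq0$.
\end{lem}

\begin{proof}
Since $e$ is arbitrary, it suffices to find one. Suppose that there is none. Let $M$ be the representation given by Proposition~\ref{circle}, and put $\mathcal M=\phi_*\Fpb\otimes M$. This sheaf has no non-zero section with finite support. The generic stalk of $\mathcal M^H$ is non-zero, because a $p$-group has non-zero invariants in $M$. Choose an irreducible Galois submodule of that stalk, and let $\cN\subset\mathcal M$ be the sheaf of sections whose generic germs lie in it. Then $\cN\subset\mathcal M^H$, and neither $\cN$ nor $\mathcal M/\cN$ has a non-zero section with finite support. Therefore $H^0_c(\cN\otimes\cL_\chi)=0$, and $H^1_c(\cN\otimes\cL_\chi)$ injects into $H^1_c(\mathcal M\otimes\cL_\chi)$. Also $H^2_c$ vanishes for $p$-torsion sheaves on a curve over $\Fpb$. So $\cN\otimes\cL_\chi$ has no compactly supported cohomology when $\ell^e$ divides the order of $\chi$.

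Descend $\cN$ to a finite field, and let $\theta_q:\F_q^\times\to\Fpb$ be its trace function over an extension $\F_q$. The trace formula holds for constructible sheaves with coefficients in a finite field of characteristic $p$ \cite[Fonctions $L$ mod $\ell^n$ et mod $p$]{SGA4}. It shows that $\sum_x\chi(x)\theta_q(x)=0$ for every character $\chi$ of $\F_q^\times$ of order divisible by $\ell^e$. Let $\xi\in\mu_{\ell^d}$, and suppose that $\ell^{e+d}$ divides $q-1$. All the other characters are then trivial on $\xi$. Since $q-1$ is invertible in $\Fpb$, Fourier inversion gives
\begin{equation}\label{invariant}
\theta_q(\xi x)=\theta_q(x)\qquad(x\in\F_q^\times).
\end{equation}

Absolutely irreducible representations are determined by their traces. By~\eqref{invariant} and Chebotarev's theorem, the generic stalk of $\cN$ is thus isomorphic to its translate by every $\xi\in\mu_{\ell^\infty}$. So the smooth projective curve which it cuts out has infinitely many automorphisms preserving the set of points above $0$ and $\infty$. This curve must be a line with exactly two such points. Hence it is a Kummer covering, and $\cN$ is a subsheaf of some $\cL_{\chi_0}$, equal to it outside a finite set. That set consists of the zeros of the $\theta_q$. By~\eqref{invariant} it is stable under $\mu_{\ell^\infty}$, so it is empty. Thus $\cL_{\chi_0}\subset\mathcal M^H$.

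Let $n$ be the order of $\chi_0$. We obtain a non-zero $H$-equivariant locally constant function $W_n\to M$. The group $\mu_n$ acts transitively on the connected components of $W_n$, and commutes with $H$. So $H$ permutes these components through a cyclic quotient $H/H_1$, and $M^{H_1}\ne0$. Then $H_1$ acts trivially on $M$, which contradicts $\dim M\ge2$.
\end{proof}

Next we realize the $m$-th power map on a modular curve.

\begin{lem}\label{modular}
Let $m>0$ be even and prime to $p$. Let $n>2m+4$ be a power of $p$, and $C=Y_1(2n)$ over $\Z[1/2p]$. There are a morphism $f:C\to V$ and an open immersion of the punctured disc $0<|z|<1$ into $C^{\rm an}$, defined over $\Q_p$, on which $f=1+2z^m$.
\end{lem}

\begin{proof}
The curve $C$ classifies elliptic curves with a point $T$ of order $2$ and a point $P$ of order $n$. Locally on $C$, write the universal curve as $y^2=x(x^2+bx+c)$ with $T=(0,0)$. The function $s=(x^2-c)/2y$ satisfies $s(Q)^2=x(2Q)$. Put
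$$f=\pm\frac{s(\frac m2P)}{s((\frac m2+1)P)},\qquad\text{so that}\qquad f^2=\frac{x(mP)}{x((m+2)P)} .$$
This does not depend on the equation. In every fibre, the points $mP$ and $(m+2)P$ differ from $0$ and $T$, and are neither equal nor opposite. Hence $f$ and $f^2-1$ are units.

Send $z$ to the Tate curve $\Gm/z^{n\Z}$, with $T=-1$ and $P=z$. This map is \'etale and injective on geometric points, so it is an open immersion. Up to an affine change, the $x$-coordinate of a point $h\in\Gm$ is $\sum_{\nu\in\Z}z^{n\nu}h/(1-z^{n\nu}h)^2$. This series equals $-\frac14+O(z^n)$ at $T$, and $z^j+O(z^{j+1})$ at $jP$ for $0<j<n/2$. Hence $f^2\in1+4z^m+z^{m+1}\Z_p[[z]]$, and for one choice of the sign we have $f\in1+2z^m(1+z\Z_p[[z]])$. As $m$ is prime to $p$, the last factor has an $m$-th root in $1+z\Z_p[[z]]$. We absorb this root into the coordinate.
\end{proof}

Let $Z\to C_R$ be the pullback of $Y$ by $f$, and let $\bar Z$ be the smooth compactification of $Z_{\overline{K}}$.

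\begin{lem}\label{global}
The extension of $K$ cut out by $H^1(\bar Z,\F_p)$ is contained in $\Omega$.
\end{lem}

\begin{proof}
The group $H^1(\bar Z,\F_p)$ is a quotient of $H^1_c(Z_{\overline{K}},\F_p)$, which is unramified outside $2p$ by (L). Let $\gamma$ be an element of a wild inertia group above $2$. The curve $X_1(2n)$ has level $\Gamma_0(2)\cap\Gamma_1(n)$. So it is semistable at $2$~\cite{DR}, and its cusps are defined over $\Q(\mu_n)$. Hence $\gamma$ acts unipotently on $H^*_c(C_{\overline{K}},\F_p)$, and therefore trivially. Since $Y$ is tame at $2$, (V) shows that the Brauer trace of $\gamma$ on $H^2_c(Z_{\overline{K}},\F_p)-H^1_c(Z_{\overline{K}},\F_p)$ equals that of the identity.

The Tate curve gives a $\Q_2$-point of $C$. By (V), $\gamma$ fixes the points of $Z$ above it, and these meet every geometric component of $Z$. So $\gamma$ acts trivially on $H^2_c$, and it follows that it acts trivially on $H^1_c$.
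\end{proof}

\begin{prop}\label{tame}
The group $N$ is contained in the wild inertia group of $\Q_p$.
\end{prop}

\begin{proof}
Suppose not. In the tame quotient of $\Gal(\Qpb/\Q_p)$, the inertia group $\prod_{\ell\ne p}\Z_\ell(1)$ is its own centralizer, so it meets every non-trivial normal subgroup. Hence $N$ contains an inertia element $\sigma$ with non-trivial tame image $\tau$. Tame inertia is torsion-free, so we may replace $\sigma$ by a power. We may thus assume that $\sigma$ fixes $\varpi$, preserves $Y_A$ and acts trivially on $W$. Choose $\ell$ such that the $\ell$-component of $\tau$ is non-trivial. For large $e$, we have $\chi(\tau)\neq1$ whenever $\ell^e$ divides the order of $\chi$. By Lemma~\ref{mellin} and~\eqref{decomp}, there is an even $m$ prime to $p$ such that
\begin{equation}\label{big}
\dim\,(\tau-1)H^1_c(W_m,\Fpb)>2|H|,
\end{equation}
where $\tau$ acts through $\mu_m$. We form $f$ and $\bar Z$ for this $m$.

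Let $\cZ$ be the normalization in $\bar Z_{\Qpb}$ of the projective line over $\overline{\Z}_p$ with coordinate $v$, and let $\cZ_s$ be its special fibre. The part of $\cZ_s$ above $\Gm$ is the canonical reduction of the inverse image of $A$ in $\bar Z$. The circle $A'=\{|z|^m=r\}$ is open and compact in $f^{-1}(A)$. So $Y_A\times_AA'$ is a union of connected components of that inverse image. The map $A'\to A$ is given by $v=(z/\varpi^{1/m})^m$, and its reduction is \'etale. Hence the reduction of $Y_A\times_AA'$ is $W_m$. In this way $W_m$ is an open subscheme of $\cZ_s$, on which $\sigma$ acts as the image of $\tau^{\pm1}$ in $\mu_m$.

Consider the $\sigma$-equivariant maps
$$H^1_c(W_m,\Fpb)\longrightarrow H^1(\cZ_s,\Fpb)=H^1(\cZ,\Fpb)\longrightarrow H^1(\bar Z,\Fpb).$$
The equality is proper base change, and the last map is injective because $\cZ$ is normal. The dimension of the kernel of the first map is at most the number of boundary points of $W_m$ in its closure. This number is at most $2|H|$, since $W_m$ is finite of degree at most $|H|$ over $\Gm$. By Lemma~\ref{global}, $\sigma$ acts trivially on $H^1(\bar Z,\Fpb)$. So $(\tau-1)H^1_c(W_m,\Fpb)$ lies in the kernel, which contradicts~\eqref{big}.
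\end{proof}

\section{Wild inertia at $p$}\label{s:wild}
We use the $p$-adic theorem of Waldschmidt and Masser (\cite{Wa}; see also~\cite{Da}) in the following form. {\it Let $\Lambda$ be a $d\times n$ matrix of $p$-adic logarithms of algebraic numbers, of rank less than $dn/(d+n)$. Then ${}^tx\Lambda y=0$ for some non-zero $x\in\Q^d$ and $y\in\Q^n$.} In particular, if the entries of $\Lambda$ are linearly independent over $\Q$ and $n>d(d-1)$, then $\Lambda$ has rank $d$.

\begin{prop}\label{wild}
Every element of $L$ is a $p$-th power in $L$.
\end{prop}

\begin{proof}
We first show that $\Omega\cap\Q_p$ contains number fields with arbitrarily many complex places. Let $\mathrm{Cl}$ be the class group of $\Q(\mu_{p^j})$, of order $h^+h^-$, and put $\delta=[\Q(\mu_{p^j})^+:\Q]$. The prime above $p$ is principal, so it splits completely in the Hilbert class field. Let $k_j$ be the intersection of that field with $\Q_p$. The complex embeddings of $k_j$ form a torsor under $\mathrm{Cl}$. So the number of real ones is at most the number of classes fixed by complex conjugation. By the ambiguous class number formula, this is at most $2^\delta h^+$. Since $h^-/2^\delta\to\infty$ \cite[Theorem 4.20]{Was}, the number of complex places of $k_j$ tends to infinity with $j$.

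Let $\alpha\in L^\times$. Choose a finite Galois extension $K_1$ of $\Q$ in $\Omega$ such that $\alpha$ lies in $F=K_1\Q_p$. Let $\Delta=\Gal(F/\Q_p)$, of order $d$, and fix $n>d(d-1)$. Choose a number field $k$ between $K_1\cap\Q_p$ and $\Omega\cap\Q_p$ with more than $n$ complex places. Then $K_1k\subset F$ and $\Gal(K_1k/k)=\Delta$. The complex places of $k$ split completely in $K_1k$. By Dirichlet's theorem, $K_1k$ therefore has units $\eta_1,\dots,\eta_n$ which generate a free $\Z[\Delta]$-module of rank $n$. Replacing them by powers, we may take them close to $1$ in $F$. The entries of the matrix $(\log\rho(\eta_i))_{\rho\in\Delta,\,i\le n}$ are linearly independent over $\Q$, so its rank is $d$. This means that the $\log\eta_i$ span $F$ over $\Q_p$. Hence the group
$$U=p^{\Z}\,\eta_1^{\Z_p}\cdots\eta_n^{\Z_p}$$
has finite index in $F^\times$.

All $p$-power roots of $p$ and of the $\eta_i$ lie in $\Omega$. So every element of $U$ is a $p^i$-th power in $L$ for all $i$. Take $b$ prime to $p$ and $i\ge0$ such that $\alpha^{bp^i}\in U$. Then $\alpha^{bp^i}=\beta^{p^{i+1}}$ with $\beta\in L$, so $\alpha^b/\beta^p$ is a root of unity of $p$-power order. As $L$ contains $\mu_{p^\infty}$, the element $\alpha^b$ is a $p$-th power in $L$, and so is $\alpha$.
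\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{tame}, $N$ is a pro-$p$ group. By Proposition~\ref{wild} and Kummer theory, it has no quotient of order $p$. Hence $N=1$.
\end{proof}

\begin{cor}
Let $p\ge5$. Every finite extension of $\Q_p$ is a completion of a number field which is unramified outside $\{2,p\}$ and tamely ramified at $2$. In particular, every positive integer divides the degree of such a number field.
\end{cor}

\begin{proof}
Let $F$ be a finite extension of $\Q_p$. By Theorem~\ref{main}, $F\subset K_1\Q_p$ for some finite Galois extension $K_1$ of $\Q$ in $\Omega$. The subfield of $K_1$ fixed by $\Gal(K_1\Q_p/F)$ has completion $F$. Moreover $[F:\Q_p]$ divides $[K_1:\Q]$.
\end{proof}

\begin{rem}\rm
The hypothesis $p\ge5$ is needed in Step 4 of Proposition~\ref{seed}, where the two traces differ by $2^7\cdot3^2$. The prime $2$ enters twice: the points $u=\pm1$ meet modulo $2$, and the square root in Lemma~\ref{modular} requires level $\Gamma_0(2)$.
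\end{rem}

\end{document}
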